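\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{conjecture}[definition]{Conjecture}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\e}{\mathrm e}

\title[Irreducibility of Bernoulli polynomials]{Almost all Bernoulli polynomials of even degree are irreducible}
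\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bernoulli polynomial $B_n(x)$ is expected to be irreducible over $\Q$ for every even $n$. Since work of Carlitz in 1952 this has been known along certain families of indices, which have density zero. In this paper we prove it, unconditionally, for a set of even indices of relative density one.

We next show that for almost all even $n$ the Galois group of $B_n$ has index at most $2$ in the group of all permutations of the roots that commute with $x\mapsto 1-x$. For almost all odd $n$ we obtain an irreducible factor of degree larger than $n-(\log n)^{0.45}$.

The proofs rest on a local constraint: if $p$ is a large prime and $p-1$ divides $n-r$, then the degree of a small factor of $B_n$ differs from a multiple of $r$ by at most the number of roots of $B_r$ modulo $p$. We bound that number on average, produce many pairs $(r,p)$ by means of an estimate of Duke--Friedlander--Iwaniec, and show with Vinogradov's method that the resulting constraints are incompatible.
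\end{abstract}

\maketitle

\section{Introduction}

The theorem of von Staudt and Clausen determines the denominators of the Bernoulli numbers $b_j$. Carlitz \cite{carlitz} realized that this information is sometimes enough to prove the irreducibility of the Bernoulli polynomial
$$B_n(x)=\sum_{j=0}^n\binom nj b_jx^{n-j}.$$
Indeed, if $p$ is an odd prime and $n=m(p-1)$ with $1\le m<p$, then the reciprocal polynomial of $pB_n$ is Eisenstein at $p$.

For odd $n\ge3$ the polynomial $B_n$ vanishes at $0$, $1/2$ and $1$, and Brillhart \cite{brillhart} found the additional factor $x^2-x-1$ of $B_{11}$. In even degree no factorization is known, and there is the following long-standing expectation.

\begin{conjecture}\label{conj}
For every even $n\ge2$, the polynomial $B_n$ is irreducible over $\Q$.
\end{conjecture}

Let us recall the earlier results. Carlitz also treated the indices $2^t$ and $m(p-1)p^t$, and McCarthy \cite{mccarthy} added another Eisenstein family. Kimura \cite{kimura} gave lower bounds for the degree of an irreducible factor. Inkeri \cite{inkeri} determined the rational roots, and the work of Brillhart \cite{brillhart} and Dilcher \cite{dilcher} shows that all roots are simple. In the Eisenstein families the index is a multiple of $p-1$ with very few non-zero digits in base $p$, so by a theorem of Erd\H os and Wagstaff \cite{EW} these families have density zero. To our knowledge Conjecture \ref{conj} has not been established for any set of indices of positive density. For the different family of higher order Bernoulli polynomials $B_m^{(m)}$, Adelberg and Filaseta \cite{AF} proved that a positive proportion are Eisenstein.

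Our main result establishes Conjecture \ref{conj} for almost all indices. Throughout, \emph{almost all} means all outside a set of natural density zero.

\begin{theorem}\label{main: irreducible}
For almost all even $n$, the polynomial $B_n$ is irreducible over $\Q$.
\end{theorem}

The proof uses primes $p$, slightly larger than $\sqrt n$, for which $p-1$ divides a nearby integer $n-r$. Over $\Q_p$ the integral roots of $B_n$ then fall into $p$ clusters of size $r$, and Kummer's congruences show that a cluster can break up only above a root of $B_r$ modulo $p$. Hence the degree $k\le n/2$ of a rational factor is close to a multiple of $r$, provided that $B_r$ has few roots in $\F_p$. We call this the \emph{near-divisibility principle} (Theorem \ref{principle}).

The main difficulty is to count those roots without any hypothesis on zeta functions. When $r$ is a little smaller than $\sqrt{\log n}$ and belongs to Carlitz's family, we can show that at least half of the relevant primes give no root. This rules out the smallest $k$. For larger $r$ we only know that the number of roots is typically $O(r\sqrt{\log r/\log n})$. On the other hand, Vinogradov's method shows that $k/r$ is equidistributed modulo $1$ for all large $k\le n$ once $\log r$ is somewhat larger than $(\log n)^{2/3}$. The two bounds can be combined if the proportion of $r$ for which a suitable $p$ exists is appreciably larger than $(\log n)^{-1/6}$. We prove that for almost all $n$ this proportion is $\gg(\log n)^{-0.14}$ (Theorem \ref{many witnesses}).

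The parity of $n$ matters only for the smallest $k$, and so we also obtain the following.

\begin{theorem}\label{main: odd}
For almost all odd $n$, the polynomial $B_n$ has an irreducible factor over $\Q$ of degree larger than $n-(\log n)^{0.45}$.
\end{theorem}

Finally we turn to Galois groups. For even $n$ we have $B_n(1-x)=B_n(x)$, so the Galois group of $B_n$ is a subgroup of the wreath product $C_2\wr S_{n/2}$.

\begin{theorem}\label{main: galois}
For almost all even $n$, the Galois group of $B_n$ over $\Q$ has index at most $2$ in $C_2\wr S_{n/2}$. In particular, no root of $B_n$ can be expressed by radicals.
\end{theorem}

Here the same primes $p$ provide inertia groups that force primitivity. This is the only one of our results that depends, through \cite{CNT}, on the classification of finite simple groups.

Several ingredients have precedents. Combining Newton polygons at different primes is classical, and Filaseta \cite{filaseta} used Newton polygons to prove that almost all Bessel polynomials are irreducible. Integers with a large divisor of the form $p-1$ were counted by McNew--Pollack--Pomerance \cite{MPP} and by Ford \cite{ford}. We need such integers in very short intervals, and the weights we use for this are standard in the multiplication table problem \cite{HT}. Lemma \ref{few roots} is a collision count in the spirit of Gallagher's larger sieve \cite{gallagher}. Exponential sums with reciprocals were used to exclude simultaneous congruence conditions by Granville and Ramar\'e \cite{GR}. Our method averages over $n$ in an essential way, and Conjecture \ref{conj} for every even $n$ remains open.

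\section{The near-divisibility principle}

This section is purely local. We use the identities
$$B_n(x+1)-B_n(x)=nx^{n-1},\qquad B_n(x+t)=\sum_{i=0}^n\binom niB_{n-i}(x)t^i,$$
and two classical facts about an odd prime $p$. By von Staudt--Clausen, $pb_j$ is $p$-integral, and modulo $p$ it equals $-1$ if $j$ is a positive multiple of $p-1$, and $0$ otherwise. By Kummer, if $j,j'\ge2$ and $j\equiv j'\not\equiv0\bmod p-1$, then $b_j/j$ and $b_{j'}/j'$ are $p$-integral and congruent modulo $p$.

\begin{definition}
A pair $(r,p)$, with $p$ an odd prime, is \emph{admissible} for $n$ if
$$n=m(p-1)+r\quad\text{for an integer $m$ with }\ 0\le r<m\le p-1.$$
For $r<p-1$ the polynomial $B_r$ is $p$-integral, and we write $\rho_r(p)$ for the number of its roots in $\F_p$, counted with multiplicity.
\end{definition}

\begin{theorem}\label{principle}
Let $(r,p)$ be admissible for $n$, with $r\ge2$. If $B_n$ has a divisor in $\Q[x]$ of degree $k<n-rp$, then
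$$\dist(k,r\Z)\le\rho_r(p).$$
\end{theorem}

We need two lemmas. Observe that for an admissible pair the expansion of $n$ in base $p$ is
\begin{equation}\label{digits}
n=n_1p+n_0,\qquad n_1=m-1\ge r,\qquad n_0=p-m+r>r.
\end{equation}
In particular $p\nmid n$.

\begin{lemma}\label{clusters}
Let $(r,p)$ be admissible for $n$. Over $\Q_p$ there is a factorization into monic polynomials
$$B_n=F_\infty\prod_{a=0}^{p-1}F_a,$$
where $F_a\in\Z_p[x]$ reduces to $(x-a)^r$, and $F_\infty$ is irreducible of degree $n-rp$ and defines a totally and tamely ramified extension. In particular $B_n$ is irreducible if $r=0$.
\end{lemma}

\begin{proof}
Modulo $p$ we have $pB_n\equiv-\sum\binom njx^{n-j}$, the sum being over positive multiples $j$ of $p-1$. By Lucas' theorem the non-zero terms are those with $j=j_1p+j_0$, where $0\le j_1\le n_1$ and $0\le j_0\le n_0$. Since $n_1+n_0=p-1+r<2(p-1)$, they satisfy $j_1+j_0=p-1$. Thus the exponents $n-j$ that occur are $ip+(r-i)$ for $0\le i\le r$. The reduction of $pB_n$ therefore has degree $rp$ and is divisible by $x^r$. It is invariant under $x\mapsto x+1$, so it is a non-zero multiple of $(x^p-x)^r$.

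The leading coefficient of $pB_n$ is $p$, so the Newton polygon ends with the edge from $(rp,0)$ to $(n,1)$. This gives $F_\infty$, whose degree $(m-r)(p-1)$ is prime to $p$. Hensel's lemma gives the $F_a$.
\end{proof}

\begin{lemma}\label{inside a cluster}
Suppose moreover that $r\ge2$, and let $\kappa\ge0$ be the multiplicity of $a$ as a root of $B_r$ modulo $p$. If $\kappa<r/2$, then $F_a$ has an irreducible factor over $\Q_p$ of degree at least $r-\kappa$.
\end{lemma}

\begin{proof}
Let $v_i$ be the valuation of $p\binom niB_{n-i}(a)$, the coefficient of $t^i$ in $pB_n(a+t)$. By the previous proof, $v_i\ge1$ for $i<r$ and $v_r=0$.

We claim that $v_\kappa=1$. For $j\ge2$ we have $B_j(a)/j=b_j/j+\sum_{0<i<a}i^{j-1}$. As $2\le r-\kappa\le p-2$, Kummer's congruence gives
$$\frac{B_{n-\kappa}(a)}{n-\kappa}\equiv\frac{B_{r-\kappa}(a)}{r-\kappa}\pmod p.$$
The right side is a unit, because $\binom r\kappa B_{r-\kappa}(a)$ is the coefficient of $t^\kappa$ in $B_r(a+t)$. By \eqref{digits}, the integer $\binom n\kappa(n-\kappa)=n(n-1)\cdots(n-\kappa)/\kappa!$ is a unit too. The claim follows.

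Let $i_0\le\kappa$ be minimal with $v_{i_0}=1$. Since $i_0<r/2$, the line through $(i_0,1)$ and $(r,0)$ has height less than $2$ on $[0,i_0]$. These two points therefore bound an edge of the Newton polygon, which yields an irreducible factor of $F_a$ of degree $r-i_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{principle}]
A divisor of degree $k<n-rp$ is coprime to $F_\infty$, so $k=\sum_ak_a$, where $k_a$ is the degree of a divisor of $F_a$. Let $\kappa_a$ be the multiplicity of $a$ as a root of $B_r$ modulo $p$. Then $\dist(k_a,\{0,r\})\le\kappa_a$: this follows from Lemma \ref{inside a cluster} if $\kappa_a<r/2$, and is trivial otherwise. Now sum over $a$.
\end{proof}

\section{Roots of Bernoulli polynomials modulo large primes}

In this section we bound $\rho_r(p)$ on average over $p$. For the rest of the paper $X$ is a large real number, and
$$\ell=\log X,\qquad L=\log\log X,\qquad \eta=10^{-3},\qquad I=\bigl(X^{1/2+\eta/4},X^{1/2+\eta/2}\bigr].$$
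The letters $p,q$ denote primes. The sum $\sum_{p\in I}1/p$ tends to a positive constant.

Let $2\le r\le X^\eta$, and let $F\in\Z[x]$ be a primitive irreducible factor of $B_r$. The polynomial $B_r\prod_{q\le r+1}q$ has integer coefficients of size $r^{O(r)}$. Hence no $p\in I$ divides the leading coefficient of $F$, and the Mahler measure and the discriminant of $F$ satisfy
\begin{equation}\label{size}
\log M(F)\ll r\log r,\qquad \log|\disc F|\ll r^2\log r.
\end{equation}

\begin{lemma}\label{few roots}
Let $\rho_F(p)$ be the number of roots of $F$ in $\F_p$, counted with multiplicity. Then
$$\sum_{p\in I}\frac{\rho_F(p)}p\ll1+r\sqrt{\frac{\log r}{\ell}}.$$
\end{lemma}

\begin{proof}
For $h\in\Z[x]$ and $p\in I$, considering multiplication by $h$ on $\Z_p[x]/(F)$ shows that
\begin{equation}\label{resultant}
v_p(\Res(F,h))\ge\dim\F_p[x]/(F,h).
\end{equation}
Let $\rho'(p)$ be the number of distinct roots. Taking $h=F'$ gives $\rho_F(p)-\rho'(p)\le v_p(\disc F)$. By \eqref{size} these differences contribute $O(1)$ to our sum, so it suffices to treat $\rho'$.

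Put $d=\deg F$, $j=\min(d,\lceil\sqrt{\ell/\log r}\rceil)$ and $H=\lceil X^{1/j}\rceil$. Consider the $H^j$ polynomials of degree less than $j$ with coefficients in $\{0,\dots,H-1\}$. For $p\in I$ and $a\in\F_p$, Cauchy--Schwarz shows that at least $H^{2j}/p-H^j\ge H^{2j}/(2p)$ ordered pairs $g\ne g'$ of them satisfy $g(a)=g'(a)$. Since $F$ is irreducible and $\deg(g-g')<d$, we have
$$0<|\Res(F,g-g')|\le M(F)^j(jH)^d.$$
Summing \eqref{resultant} over all pairs and all $p\in I$, with weight $\log p$, we obtain
$$\sum_{p\in I}\frac{\rho'(p)\log p}{2p}\le j\log M(F)+d\log(jH)\ll jr\log r+\frac{d\ell}{j}.$$
Dividing by $\ell$ gives the result.
\end{proof}

For very small $r$ we can do much better. Only an upper bound for the number of roots is needed, and so an exceptional zero does no harm.

\begin{lemma}\label{no roots}
Uniformly for even $r$ with $2\le r\le\ell^{0.47}$ and $B_r$ irreducible, we have
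$$\sum_{p\in I,\ \rho_r(p)>0}\frac1p\le\Bigl(\frac12+o(1)\Bigr)\sum_{p\in I}\frac1p.$$
\end{lemma}

\begin{proof}
Let $F$ be the primitive integral multiple of $B_r$, let $K=\Q[x]/(F)$ and let $\mathcal L=\log|\disc K|$. By \eqref{size} we have $\mathcal L\le\log|\disc F|=o(\ell)$. So no $p\in I$ divides $\disc F$, and $\rho_r(p)$ is the number of primes of $K$ of norm $p$. This number is even: the roots are simple and stable under $a\mapsto1-a$, and $1/2$ could only be a root of even multiplicity. It is therefore enough to prove that
\begin{equation}\label{landau}
\sum_{p\in I}\frac{\rho_r(p)}p\le\sum_{p\in I}\frac1p+o(1).
\end{equation}

For $1<s\le2$, the Hadamard factorization and Minkowski's bound $r\ll\mathcal L$ give
$$-\frac{\zeta_K'}{\zeta_K}(s)=\frac1{s-1}-\sum_\omega\re\frac1{s-\omega}+O(\mathcal L),$$
where $\omega$ runs over the non-trivial zeros. The left side is positive, so at $s_0=1+1/\mathcal L$ the sum over $\omega$ is $O(\mathcal L)$. By \cite[Lemma 3]{stark}, at most one zero satisfies $|1-\omega|<1/(4\mathcal L)$, and such a zero $\beta$ is real and simple. For every other zero and $1<s\le s_0$ we have $|s_0-\omega|\le5|s-\omega|$, whence $0\le\re(s-\omega)^{-1}\le25\re(s_0-\omega)^{-1}$. Thus
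$$-\frac{\zeta_K'}{\zeta_K}(s)+\frac1{s-\beta}=\frac1{s-1}+O(\mathcal L)\qquad(1<s\le s_0),$$
where terms involving $\beta$ are omitted if it does not exist.

Take $s=1+t/\ell$, with $t>0$ fixed, and divide by $\ell$. We find that the positive measure
$$\sum_{\mathfrak a}\frac{\Lambda_K(\mathfrak a)}{\ell\,N\mathfrak a}\,\delta_{(\log N\mathfrak a)/\ell}+\exp(-(1-\beta)\ell u)\,du$$
on $[0,\infty)$ has Laplace transform $1/t+o(1)$. By the continuity theorem \cite[XIII.1]{feller}, it converges vaguely to Lebesgue measure along any sequence of pairs $(X,r)$ with $X\to\infty$. Integrating $1/u$ over $[1/2+\eta/4,1/2+\eta/2]$ and keeping only the ideals of prime norm gives \eqref{landau}.
\end{proof}

\section{Shifted prime divisors in short intervals}

The aim of this section is to show that a typical $n$ has many admissible pairs to which Theorem \ref{principle} can usefully be applied.

Fix a smooth function $\psi\ge0$ of integral $1$, supported in $[1/2,3]$ and positive on $[1,2]$. From now on $n$ is a random integer, chosen with probability proportional to $\psi(n/X)$, and $\Prob,\E$ refer to this choice. An event of probability $\varepsilon$ contains $O(\varepsilon X)$ integers of $[X,2X]$. We write $\delta$ for a small positive absolute constant, which may change from line to line, and $\tau$ for the divisor function.

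Let $\PP$ be the set of $p\in I$ such that $p-1$ has at most $(1+\eta)L$ prime factors, counted with multiplicity. The normal number of prime factors of $p-1$ is $\log\log p$ (see \cite{erdos,EP}), so
$$\sigma:=\sum_{p\in\PP}\frac1{p-1}=\sum_{p\in I}\frac1p+o(1)\asymp1.$$

\begin{definition}
A \emph{witness} for $n$ is a pair $(r,p)$ with $2\le r\le X^\eta$, $p\in\PP$ and $p-1\mid n-r$.
\end{definition}

For $n\in[X/2,3X]$ every witness is admissible, and $rp\le X^{0.51}$. We shall prove the following two results.

\begin{theorem}\label{many witnesses}
Let $R$ be an integer with $\ell^{0.45}\le R\le\exp(\ell^{0.7})$. Put $\theta=0.14$ if $R\ge\exp(L^2)$, and $\theta=0.42$ otherwise. With probability $1-O(\ell^{-\delta})$, at least $R\ell^{-\theta}/4$ integers $r\in(R,2R]$ belong to a witness $(r,p)$ for $n$ with
$$\rho_r(p)\le R\ell^{-0.145}.$$
\end{theorem}

\begin{theorem}\label{one witness}
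Outside an event of probability $o(1)$, every even $n$ has a witness $(r,p)$ with $r>\ell^{0.45}$, $4\mid n-r$ and $\rho_r(p)=0$.
\end{theorem}

\subsection{Correlations of divisor sums}

For a real function $c$ supported on the positive integers $d\le X^{1/2+\eta}$, put
$$D_c(N)=\sum_{d\mid N}c(d),\qquad \mu(c)=\sum_d\frac{c(d)}d.$$
If $|c|\le X^\eta$ and $0\le r\le X^\eta$, Poisson summation gives $\E D_c(n-r)=\mu(c)+O(X^{-1})$.

For the second moment we use the following bound of Duke, Friedlander and Iwaniec \cite[Theorem 2]{DFI}. Write $\e(x)=\exp(2\pi ix)$, and let $\bar a$ be the inverse of $a$ modulo $b$. For an integer $t\ne0$ and arbitrary complex coefficients,
\begin{equation}\label{DFI}
\sum_{\substack{A<a\le2A,\ B<b\le2B\\(a,b)=1}}\alpha_a\beta_b\,\e\Bigl(\frac{t\bar a}b\Bigr)\ll_\varepsilon\|\alpha\|_2\|\beta\|_2\,(|t|+AB)^{3/8}(A+B)^{11/48+\varepsilon}.
\end{equation}

\begin{lemma}\label{correlation}
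Let $c,c'$ be as above, with $|c|,|c'|\le X^\eta$, and let $r\ne r'$ be integers in $[0,X^\eta]$. Then
$$\E\,D_c(n-r)D_{c'}(n-r')=\sum_{(d,d')\mid r-r'}\frac{c(d)c'(d')}{[d,d']}+O(X^{-\eta}).$$
\end{lemma}

\begin{proof}
Write $d=ga$ and $d'=gb$ with $(a,b)=1$. The conditions $d\mid n-r$ and $d'\mid n-r'$ are compatible only if $r'-r=gt$ for an integer $t$, and then they say that $n\equiv r+gat\bar a\bmod gab$. By Poisson summation this event has probability
$$\sum_{h\in\Z}\Phi_h(gab)\,\e\Bigl(\frac{ht\bar a}b\Bigr),\qquad\Phi_h(u)=\frac1u\,\widehat\psi\Bigl(\frac{hX}u\Bigr)\e\Bigl(\frac{hr}u\Bigr),$$
up to an error $O(X^{-10})$. The terms with $h=0$ give the main term.

For $h\ne0$, split $a,b$ into dyadic ranges $(A,2A]$ and $(B,2B]$. Since $gab\le X^{1+2\eta}$ and $\widehat\psi$ decays rapidly, we may assume that $|h|\le X^{3\eta}$ and $gAB\ge X^{1-\eta}$. As $g\le X^\eta$, we then have $AB\ge X^{1-2\eta}\ge|ht|$. Moreover $u^i\Phi_h^{(i)}(u)\ll1/u$ for $i\le2$, so partial summation in $a$ and $b$ replaces $\Phi_h$ by a factor $O(1/(AB))$. By \eqref{DFI}, each choice of $g,h,A,B$ contributes
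$$\ll X^{2\eta}(AB)^{-1/8}(A+B)^{11/48+\varepsilon}\ll X^{-1/96+3\eta}.$$
There are $O(X^{5\eta})$ choices, and $9\eta<1/96$.
\end{proof}

\begin{corollary}\label{interval}
Let $|c|\le2\tau$, and let $R$ be a positive integer with $2R\le X^\eta$. Then
\begin{equation}\label{offdiagonal}
\sum_{\substack{R<r,r'\le2R\\r\ne r'}}\E\,D_c(n-r)D_c(n-r')\le R^2\mu(c)^2+O(R^2X^{-\eta})+O(R^{3/2}\ell^4),
\end{equation}
and the last term can be omitted if $c\ge0$. Moreover, if $\mu(c)\gg1$, then with probability $1-O(X^{-\eta/3})$ there is an integer $r\in[2,X^\eta]$ with $D_c(n-r)>0$.
\end{corollary}

\begin{proof}
Let $N_g$ be the number of pairs $r\ne r'$ in $(R,2R]$ with $g\mid r-r'$. Then
$$0\le R^2-gN_g\le2R\min(g,R)\le2R^{3/2}g^{1/2}.$$
By Lemma \ref{correlation}, the left side of \eqref{offdiagonal} equals $\sum c(d)c(d')gN_g/(dd')+O(R^2X^{-\eta})$, where $g=(d,d')$. Both forms of the inequality follow, since $\sum\tau(d)\tau(d')g^{1/2}/(dd')\ll\ell^4$.

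For the last assertion take $R=\lfloor X^\eta/2\rfloor$. The diagonal terms are $X^{o(1)}$, so $\sum_{R<r\le2R}D_c(n-r)$ has variance $O(R^2X^{-\eta/3})$. Now apply Chebyshev's inequality.
\end{proof}

Taking for $c$ the indicator function of $\{p-1:p\in\PP\}$ and applying Lemma \ref{clusters}, we obtain a first approximation to our theorems.

\begin{corollary}\label{large factor}
For all but $O(X^{1-\eta/3})$ integers $n\in[X,2X]$, the polynomial $B_n$ has an irreducible factor of degree at least $n-X^{0.51}$.
\end{corollary}

\subsection{The weights}

An unweighted count of the representations $N=m(p-1)$ is concentrated on too few integers $N$ for Theorem \ref{many witnesses}. We remedy this by favouring cofactors $m$ with few prime factors.

Put $y=X^{1/L^2}$, and let $\Omega(m)$ be the number of prime factors $q\le y$ of $m$, counted with multiplicity. For $0<z\le1$ define
$$\nu_z(N)=\sum_{\substack{p\in\PP\\p-1\mid N}}z^{\Omega(N/(p-1))},\qquad\mu_z=\sigma\prod_{q\le y}\frac{q-1}{q-z}=\ell^{z-1}L^{O(1)}.$$
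We write $A\lesssim B$ for $A\ll BL^{O(1)}$. The standard upper bound for sums of non-negative multiplicative functions \cite[Chapter 0]{HT} gives, for fixed $0<t<2$,
\begin{equation}\label{mean value}
\sum_{m\le x}t^{\Omega(m)}\lesssim x(\log2x)^{t-1}\qquad(1\le x\le3X).
\end{equation}
In the next two lemmas $(z,\theta)$ is either $(1,0.42)$ or $(0.55,0.14)$.

\begin{lemma}\label{moments}
For $0\le r\le X^\eta$ we have $\E\,\nu_z(n-r)=\mu_z(1+O(1/\ell))$. If $2R\le X^\eta$, and if $R\ge\exp(L^2)$ in case $z\ne1$, then
$$\sum_{\substack{R<r,r'\le2R\\r\ne r'}}\E\,\nu_z(n-r)\nu_z(n-r')\le R^2\mu_z^2(1+O(1/\ell)).$$
\end{lemma}

\begin{proof}
We have $z^{\Omega(m)}=\sum_{t\mid m}\xi(t)$, where $\xi$ is multiplicative, $\xi(q^j)=(z-1)z^{j-1}$ for $q\le y$, and $\xi(q^j)=0$ for $q>y$. Also $\mu_z=\sigma\sum_t\xi(t)/t$. Rankin's trick gives
$$\sum_{t>X^{\eta/2}}\frac{|\xi(t)|}t\le X^{-\eta/(2\log y)}\prod_{q\le y}\bigl(1-q^{-1+1/\log y}\bigr)^{-1}\ll_A\ell^{-A}$$
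for every $A$. Let $c(d)$ be the sum of $\xi(t)$ over the representations $d=t(p-1)$ with $p\in\PP$ and $t\le X^{\eta/2}$. Then $|c|\le\tau$, and both $\mu(c)-\mu_z$ and $\E|\nu_z(n-r)-D_c(n-r)|$ are $O_A(\ell^{-A})$.

The functions $\nu_z$ and $|D_c|$ are at most $\tau^2$, and each moment of $\tau(n-r)$ is bounded by a power of $\ell$. By H\"older's inequality, replacing $\nu_z$ with $D_c$ changes each expectation in the statement by $O_A(\ell^{-A})$. We conclude with Corollary \ref{interval}, noting that $c\ge0$ when $z=1$.
\end{proof}

\begin{lemma}\label{truncation}
Let $\nu_z^\flat(N)=\nu_z(N)$ if $\nu_z(N)\le\mu_z\ell^\theta$, and $\nu_z^\flat(N)=0$ otherwise. Then
$$\sum_{N\le3X}\bigl(\nu_z(N)-\nu_z^\flat(N)\bigr)\ll X\mu_z\ell^{-\delta}.$$
\end{lemma}

\begin{proof}
Let $\nu^*(N)$ be the part of $\nu_z(N)$ in which $m=N/(p-1)$ satisfies $|\Omega(m)-zL|\le\eta L$. Apply \eqref{mean value} with $t=z\pm\eta$. Since $t-z-t\log(t/z)<0$ for $t\ne z$, Rankin's trick shows that
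$$\sum_{N\le3X}\bigl(\nu_z(N)-\nu^*(N)\bigr)\ll X\mu_z\ell^{-\delta}.$$
According as $\nu^*<\nu_z/2$ or not, we see that $\nu_z-\nu_z^\flat\le2(\nu_z-\nu^*)+4(\nu^*)^2/(\mu_z\ell^\theta)$. So it suffices to prove that
\begin{equation}\label{second moment}
\sum_{N\le3X}\nu^*(N)^2\ll X\mu_z^2\ell^{\theta-\delta}.
\end{equation}

Expand the square as a sum over $p,p'\in\PP$. The terms with $p=p'$ contribute at most
$$z^{(z-\eta)L}\sum_{N\le3X}\nu_z(N)\lesssim X\mu_z^2\,\ell^{1-z+(z-\eta)\log z}.$$
The last exponent is $0$ for $z=1$, and less than $0.122$ for $z=0.55$.

For $p\ne p'$ write $p-1=ga$ and $p'-1=gb$, with $(a,b)=1$ and $a\ne b$, so that $N=gabh$. Since $gab\le3X$ and $p,p'\in I$, we have $g\gg X^{\eta/2}$. Put $\lambda=1/(1+z)$. On the support of $\nu^*$ we have $\Omega(N)\le(1+z+2\eta)L$, so these terms contribute at most $\ell^{(1+z+2\eta)\log(1+z)}S$, where
$$S=\sum\lambda^{\Omega(g)}(\lambda z)^{\Omega(ab)}(\lambda z^2)^{\Omega(h)}.$$
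Here the sum is over $gabh\le3X$ with $a\ne b$ and $ga+1,gb+1\in\PP$.

Fix $a,b$ and $G\gg X^{\eta/2}$. We claim that
\begin{equation}\label{sieve}
\sum_{\substack{G<g\le2G\\ga+1,\,gb+1\in\PP}}\lambda^{\Omega(g)}\lesssim G\ell^{\lambda-3}.
\end{equation}
Choose a random set $\mathcal Q$ by including each prime $q\le y$ independently with probability $1-\lambda$. Then $\lambda^{\Omega(g)}$ is at most the probability that $g$ has no prime factor in $\mathcal Q$. For fixed $\mathcal Q$, such a $g$ avoids $2\cdot1_{q\nmid ab(a-b)}+1_{q\in\mathcal Q}$ residue classes modulo each $q\le y$. By the upper bound sieve \cite[Theorem 2.2]{HR}, and since $\sum_{q\mid ab(a-b)}1/q\le\log L+O(1)$, the number of these $g$ is $\lesssim G\ell^{-2}\prod_{q\in\mathcal Q}(1-1/q)$. Averaging over $\mathcal Q$ proves \eqref{sieve}.

Now take $G=3X/(2^iab)$ with $1\le i\ll\ell$. Summing over $h$ by \eqref{mean value}, and over $g$ by \eqref{sieve}, we get
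$$S\lesssim X\ell^{\lambda-3}\sum_{a,b\le3X}\frac{(\lambda z)^{\Omega(ab)}}{ab}\sum_{i\ll\ell}i^{\lambda z^2-1}\lesssim X\ell^{\lambda(1+z)^2-3}=X\ell^{z-2}.$$
Hence the terms with $p\ne p'$ contribute $\lesssim X\mu_z^2\,\ell^{(1+z+2\eta)\log(1+z)-z}$. This exponent is less than $0.388$ for $z=1$, and less than $0.131$ for $z=0.55$. This proves \eqref{second moment}.
\end{proof}

\subsection{Construction of witnesses}

We can now prove the two theorems stated at the start of the section.

\begin{proof}[Proof of Theorem \ref{many witnesses}]
Let $z$ correspond to $\theta$, and put $T=\sum_{R<r\le2R}\nu_z^\flat(n-r)$. By Lemmas \ref{moments} and \ref{truncation},
$$\E T=R\mu_z(1+O(\ell^{-\delta})),\qquad\E T^2\le R^2\mu_z^2(1+O(1/\ell))+O(R\mu_z^2\ell^\theta).$$
As $R\ge\ell^{\theta+0.03}$, we have $T\ge R\mu_z/2$ with probability $1-O(\ell^{-\delta})$.

Call $(r,p)\in(R,2R]\times\PP$ \emph{bad} if $\rho_r(p)>R\ell^{-0.145}$. Apply Corollary \ref{large factor} with $R$ in place of $X$. For all but $O(R^{1-\eta/3})$ values of $r$, it gives an irreducible factor $F$ of $B_r$ with $\rho_r(p)\le\rho_F(p)+R^{0.51}$. Therefore, by Lemma \ref{few roots},
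$$\sum_{(r,p)\text{ bad}}\frac1p\ll R^{1-\eta/3}+R\ell^{0.145}\Bigl(\sqrt{\frac{\log R}\ell}+R^{-0.49}\Bigr)\ll R\ell^{-\delta}.$$
By \eqref{mean value}, the expected contribution of a given $(r,p)$ to $\sum_r\nu_z(n-r)$ is $\lesssim\mu_z/p$. So, by Markov's inequality, the bad pairs contribute at most $R\mu_z/4$ with probability $1-O(\ell^{-\delta})$.

When both events occur, the integers $r$ that belong to a witness which is not bad account for at least $R\mu_z/4$ of $T$. Each of them accounts for at most $\mu_z\ell^\theta$.
\end{proof}

In the next proof the set of usable primes depends on $r$, and we know nothing about its distribution in residue classes. For this reason we first fix $n$ modulo a highly divisible integer.

\begin{proof}[Proof of Theorem \ref{one witness}]
Fix a large integer $w$, put $W=w!$, and fix an even integer $a$. Terms $o(1)$ may depend on $w$ and $a$, while the constants in $O(\cdot)$ and $\ll$ do not. By Dirichlet's theorem there is a positive integer $m_0\equiv-a/2\bmod W$ which is the product of a divisor of $W$ and a prime $m_1>W$. Put $Q=\ell^{0.46}$ and
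$$\RR=\{m_0(q-1):Q<q\le2Q,\ q\equiv-1\bmod W\},\qquad|\RR|\sim\frac Q{\varphi(W)\log Q}.$$
For large $X$, every $r\in\RR$ is even and satisfies $r\equiv a\bmod W$ and $\ell^{0.45}<r\le\ell^{0.47}$. Moreover $B_r$ is irreducible, by Lemma \ref{clusters} applied to the pair $(0,q)$.

Put $u_p=(p-1)/(p-1,W)$. Let $\PP_r$ be the set of $p\in\PP$ with $\rho_r(p)=0$ and $(u_p,Wm_1)=1$. If the second condition fails, then $p\equiv1$ modulo one of $\pi(w)+1$ fixed prime powers, each larger than $w$. Such primes have relative density $O(1/\log w)$. By Lemma \ref{no roots} we may thus assume that
$$M:=\sum_{r\in\RR}\sum_{p\in\PP_r}\frac1{p-1}\ge\frac\sigma3|\RR|.$$
Define
$$U_r=\sum_{\substack{p\in\PP_r\\Wu_p\mid n-r}}\frac1{(p-1,W)}.$$
Since $Wu_p=[W,p-1]$, we have $0\le U_r\le\nu_1(n-r)$. If $U_r>0$, then $n\equiv a\bmod W$ and $n$ has a witness of the required kind. Let $U$ be the sum of $U_r$ over those $r\in\RR$ with $\nu_1(n-r)\le\sigma\ell^{0.42}$. Lemma \ref{truncation} gives
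$$\E U=(1+o(1))M/W.$$

The diagonal terms of $\E U^2$ contribute $O(|\RR|\ell^{0.42})=o(M^2)$. By Lemma \ref{correlation}, the others contribute at most
$$\frac1W\sum_{r\ne r'}\ \sum_{\substack{p\in\PP_r,\ p'\in\PP_{r'}\\g\mid r-r'}}\frac g{(p-1)(p'-1)}+o(M^2),\qquad g=(u_p,u_{p'}).$$
The terms with $g=1$ give at most $M^2/W$. If $g>1$, then $g>w$ and $g$ is coprime to $Wm_0$. So the primes $q,q'$ attached to $r,r'$ are congruent modulo $Wg$, and in particular $g\le Q$. By the Brun--Titchmarsh inequality, the sum of $1/(p-1)$ over $p\in I$ with $g\mid p-1$ is $O(1/\varphi(g))$. By the same inequality, the number of relevant pairs $r\ne r'$ is $O(|\RR|^2/\varphi(g))$ when $g\le\sqrt Q$. It is always at most $|\RR|Q/g$. Hence the terms with $g>1$ give
$$\ll\frac1W\Bigl(|\RR|^2\sum_{g>w}\frac g{\varphi(g)^3}+|\RR|Q\sum_{g>\sqrt Q}\frac1{\varphi(g)^2}\Bigr)\ll\frac{M^2}W\Bigl(\frac1w+o(1)\Bigr).$$
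By Cauchy--Schwarz,
$$\Prob(U>0)\ge\frac{(\E U)^2}{\E U^2}\ge\frac{1-O(1/w)-o(1)}W.$$
The class $a\bmod W$ has probability $1/W+o(1)$. Summing over the $W/2$ even classes, we see that the even $n$ with no witness of the required kind have probability $O(1/w)+o(1)$. Since $w$ is arbitrary, the theorem follows.
\end{proof}

\section{Irreducibility}

In this section we prove Theorems \ref{main: irreducible} and \ref{main: odd}. The key step is the following proposition, in which $n$ may have either parity.

\begin{proposition}\label{no large factors}
With probability $1-O(\ell^{-\delta})$, the polynomial $B_n$ has no divisor in $\Q[x]$ whose degree $k$ satisfies $\ell^{0.45}\le k\le n/2$.
\end{proposition}

We use Vinogradov's estimate, in the form obtained by applying \cite[Theorem 8.25]{IK} to the function $Y/x$. There is an absolute constant $c_0>0$ such that
\begin{equation}\label{vinogradov}
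\sum_{R<r\le2R}\e(Y/r)\ll R\exp\Bigl(-c_0\frac{(\log R)^3}{(\log Y)^2}\Bigr)\qquad(R\ge2,\ Y\ge R^2).
\end{equation}

\begin{proof}[Proof of Proposition \ref{no large factors}]
Put $R_j=\lfloor\exp(\ell^{(0.7)^j})\rfloor$ for $j\ge0$, and let $J$ be minimal with $\ell^{(0.7)^J}\le L^{12}$. Then $J\ll\log L$ and $\exp(L^8)\le R_J\le\exp(L^{12})$. Apply Theorem \ref{many witnesses} to $R_1,\dots,R_J$ and to all powers of $2$ in $[\ell^{0.45},4R_J^2]$. These are $O(L^{12})$ values of $R$, so with probability $1-O(\ell^{-\delta})$ its conclusion holds for all of them.

Fix such an $n$, and suppose that $B_n$ has a divisor of degree $k\in[\ell^{0.45},n/2]$. Every witness satisfies $k<n-rp$. So, for each of our values of $R$, Theorem \ref{principle} gives
\begin{equation}\label{too many}
\#\{r\in(R,2R]:\dist(k,r\Z)\le R\ell^{-0.145}\}\ge R\ell^{-\theta}/4.
\end{equation}

Suppose first that $k\le R_J^2$. Let $R$ be the power of $2$ with $2k\le R<4k$. For every $r\in(R,2R]$ we have $\dist(k,r\Z)=k>R/4$, which contradicts \eqref{too many}.

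Otherwise $R_j^2\le k\le R_{j-1}^2$ for some $1\le j\le J$. Take $R=R_j$, so that $\theta=0.14$. For $1\le h\le\ell$ we have $\log(hk)\ll(\log R)^{10/7}$, and \eqref{vinogradov} yields
$$\sum_{R<r\le2R}\e(hk/r)\ll R\exp\bigl(-\delta(\log R)^{1/7}\bigr)\ll R\ell^{-2}.$$
By the Erd\H os--Tur\'an inequality, only $O(R\ell^{-0.145})$ integers $r\in(R,2R]$ satisfy $\dist(k/r,\Z)\le\ell^{-0.145}$. This again contradicts \eqref{too many}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main: irreducible} and \ref{main: odd}]
The conclusions of Proposition \ref{no large factors} and Theorem \ref{one witness} hold for all but $o(X)$ integers $n\in[X,2X]$. Fix such an $n$.

If all irreducible factors of $B_n$ had degree at most $n/2$, they would all have degree less than $\ell^{0.45}$, and some product of them would have degree in $[\ell^{0.45},2\ell^{0.45}]$. This is excluded. So there is an irreducible factor of degree $n-k>n/2$, and then $k<\ell^{0.45}\le(\log n)^{0.45}$. This proves Theorem \ref{main: odd}.

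If $n$ is even, it has a witness $(r,p)$ with $r>\ell^{0.45}$ and $\rho_r(p)=0$. Theorem \ref{principle} gives $r\mid k$, and hence $k=0$. This proves Theorem \ref{main: irreducible}.
\end{proof}

\section{The Galois group}

We now prove Theorem \ref{main: galois}. Let $n=2N\in[X,2X]$, suppose that $B_n$ is irreducible, and let $G\subseteq C_2\wr S_N$ be its Galois group. Let $\overline G\subseteq S_N$ be the transitive group induced on the $N$ pairs of roots $\{x,1-x\}$. We begin with two lemmas which together show that $\overline G$ is almost always primitive.

\begin{lemma}\label{blocks}
If $\overline G$ is imprimitive, then there is a prime $s$ such that $2s\mid n-r$ for every witness $(r,p)$ for $n$.
\end{lemma}

\begin{proof}
Fix a system of $t$ blocks of size $b$, where $bt=N$ and $b,t>1$. Let $(r,p)$ be a witness, and note that $r$ is even. By Lemma \ref{clusters}, an inertia group at $p$ has one orbit $\Delta$ of size $N-rp/2$ on the pairs, and its other orbits have size at most $r$. Since $p\nmid N$, every common divisor of $N$ and $|\Delta|$ divides $r/2$.

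Consider a block that meets $\Delta$. If it is contained in $\Delta$, then $\Delta$ is a union of blocks, and so $b\mid r/2$. Otherwise it meets another orbit, and thus has at most $r$ translates under inertia. These cover $\Delta$, so $b\ge|\Delta|/r>N-|\Delta|$. Then every block meets $\Delta$, and inertia is transitive on the blocks. Hence $t$ divides $|\Delta|$, and so $t\mid r/2$.

As $r<\sqrt N$, in both cases $\min(b,t)$ divides $r/2$. It also divides $N$, so any prime factor $s$ of $\min(b,t)$ has the required property.
\end{proof}

\begin{lemma}\label{no common divisor}
With probability $1-o(1)$, for every prime $s$ there is a witness $(r,p)$ for $n$ with $2s\nmid n-r$.
\end{lemma}

\begin{proof}
Theorem \ref{many witnesses} with $R=\lceil\ell^2\rceil$ gives at least $R\ell^{-0.42}/4$ values of $r\in(R,2R]$. They cannot lie in one class modulo $2s$ for any $s>\ell$.

For $s\le\ell$, write $\nu_1(u)1_{2s\nmid u}=D_c(u)$, where
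$$c(d)=\#\{p\in\PP:d=p-1\}-\#\{p\in\PP:d=[2s,p-1]\}.$$
Then $|c|\le2\tau$, and by the Siegel--Walfisz theorem
$$\mu(c)\ge\frac12\sum_{p\in\PP,\ 2s\nmid p-1}\frac1{p-1}\gg1$$
uniformly in $s$. Now apply the last part of Corollary \ref{interval} to each $s\le\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main: galois}]
By Theorem \ref{main: irreducible} and the two lemmas, for almost all even $n$ the polynomial $B_n$ is irreducible and $\overline G$ is primitive. Cameron, Neumann and Teague \cite{CNT} proved that for almost all $N$ the only primitive groups of degree $N$ are $A_N$ and $S_N$. So we may assume that $\overline G\supseteq A_N$. By Theorem \ref{one witness} we may also assume that $n$ has a witness $(r,p)$ with $4\mid n-r$.

The kernel $V$ of $G\to\overline G$ is an $A_N$-submodule of $\F_2^N$. Hence it either contains the module $V_0$ of vectors of even weight, or lies in the group generated by the central involution $\iota\colon x\mapsto1-x$.

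Suppose that the latter holds. Let $G_1$ be the commutator subgroup of the preimage of $A_N$ in $G$. It is normal in $G$, and it is either $A_N$ or its Schur double cover. In both cases the stabilizer in $G_1$ of a pair of roots is perfect, so it fixes both roots. Therefore $G_1$ has two orbits on the roots, which are interchanged by $\iota$, and every square in $G$ preserves each of them.

On the other hand, Lemma \ref{clusters} gives an inertia element $\gamma$ at $p$ that acts on the roots of $F_\infty$ as a cycle of length $D=(n-r)-r(p-1)$, and $4\mid D$. On these roots $\iota$ is a non-trivial involution commuting with $\gamma$, so it agrees with $\gamma^{D/2}$. This element is a square, and we have a contradiction.

Thus $V\supseteq V_0$. The image of $G$ in $(C_2\wr S_N)/V_0\cong C_2\times S_N$ contains $A_N$, so $G$ contains the subgroup $V_0\rtimes A_N$ of index $4$. Choose one root $x_i$ from each pair. Then $V_0\rtimes A_N$ fixes $\prod_i(x_i-1/2)$, whose square is
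$$(-1)^NB_n(1/2)=(-1)^N(2^{1-n}-1)b_n.$$
This number has $3$-adic valuation $-1$, so it is not a square in $\Q$. Hence $G$ is strictly larger than $V_0\rtimes A_N$, and its index is at most $2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} A. Adelberg and M. Filaseta, \emph{On $m$th order Bernoulli polynomials of degree $m$ that are Eisenstein}, Colloq. Math. 93 (2002), 21--26.

\bibitem{brillhart} J. Brillhart, \emph{On the Euler and Bernoulli polynomials}, J. Reine Angew. Math. 234 (1969), 45--64.

\bibitem{CNT} P. J. Cameron, P. M. Neumann and D. N. Teague, \emph{On the degrees of primitive permutation groups}, Math. Z. 180 (1982), 141--149.

\bibitem{carlitz} L. Carlitz, \emph{Note on irreducibility of the Bernoulli and Euler polynomials}, Duke Math. J. 19 (1952), 475--481.

\bibitem{dilcher} K. Dilcher, \emph{On multiple zeros of Bernoulli polynomials}, Acta Arith. 134 (2008), 149--155.

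\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bilinear forms with Kloosterman fractions}, Invent. Math. 128 (1997), 23--43.

\bibitem{erdos} P. Erd\H os, \emph{On the normal number of prime factors of $p-1$ and some related problems concerning Euler's $\varphi$-function}, Quart. J. Math. 6 (1935), 205--213.

\bibitem{EP} P. Erd\H os and C. Pomerance, \emph{On the normal number of prime factors of $\varphi(n)$}, Rocky Mountain J. Math. 15 (1985), 343--352.

\bibitem{EW} P. Erd\H os and S. S. Wagstaff, Jr., \emph{The fractional parts of the Bernoulli numbers}, Illinois J. Math. 24 (1980), 104--112.

\bibitem{feller} W. Feller, \emph{An introduction to probability theory and its applications}, Vol. II, 2nd ed., Wiley, 1971.

\bibitem{filaseta} M. Filaseta, \emph{The irreducibility of almost all Bessel polynomials}, J. Number Theory 27 (1987), 22--32.

\bibitem{ford} K. Ford, \emph{Integers divisible by a large shifted prime}, Acta Arith. 178 (2017), 163--180.

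\bibitem{gallagher} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971), 77--81.

\bibitem{GR} A. Granville and O. Ramar\'e, \emph{Explicit bounds on exponential sums and the scarcity of squarefree binomial coefficients}, Mathematika 43 (1996), 73--107.

\bibitem{HR} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.

\bibitem{inkeri} K. Inkeri, \emph{The real roots of Bernoulli polynomials}, Ann. Univ. Turku. Ser. A I 37 (1959).

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem{kimura} N. Kimura, \emph{On the degree of an irreducible factor of the Bernoulli polynomials}, Acta Arith. 50 (1988), 243--249.

\bibitem{mccarthy} P. J. McCarthy, \emph{Irreducibility of certain Bernoulli polynomials}, Amer. Math. Monthly 68 (1961), 352--353.

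\bibitem{MPP} N. McNew, P. Pollack and C. Pomerance, \emph{Numbers divisible by a large shifted prime and large torsion subgroups of CM elliptic curves}, Int. Math. Res. Not. (2017), 5525--5553.

\bibitem{stark} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. 23 (1974), 135--152.

\end{thebibliography}

\end{document}
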